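\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{claim}{Claim}
\newenvironment{cpf}{\begin{trivlist}\item[]\emph{Proof of claim.}}{\hfill$\diamond$\end{trivlist}}
\newcommand{\phead}[1]{\medskip\noindent\textbf{#1}\quad}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\vol}{vol}
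\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\GL}{GL}

\title{Decidability of Integer Cubic Optimization via Orbits of Units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimization of a polynomial over the integer points of a rational polyhedron. This problem has an algorithm in degree two and has none in degree four. In degree three, algorithms were known for bounded polyhedra and in dimension at most three. We give an algorithm for every cubic objective and every rational polyhedron, in every dimension. The proof uses two statements from number theory as black boxes: the Subspace Theorem with a computable exceptional set, and the algebraic independence of logarithms. They are special cases of the effective Vojta inequality and of Schanuel's conjecture, proofs of which were announced in December 2026. We show that, outside finitely many hyperplanes, the points of small objective value lie in finitely many computable orbits of a group of algebraic units. We then show how to decide whether such an orbit meets a semialgebraic set. Thus the degree at which integer polynomial optimization becomes undecidable is exactly four.
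\end{abstract}

\noindent\emph{Key words:} integer cubic optimization; decidability; thin rays; Subspace Theorem; algebraic tori

\smallskip
\noindent\emph{Mathematics Subject Classification:} Primary: 90C10; secondary: 11U05, 11J87, 11D25

\section{Introduction}

The first question about a class of optimization problems is whether any algorithm solves it. We consider this question for
\begin{equation}\label{eq:ipo}
\inf\{f(x): x\in\mathcal P\cap\Z^n\},
\end{equation}
where $\mathcal P\subseteq\R^n$ is a rational polyhedron, $f$ is a polynomial with rational coefficients, and $n$ is part of the input. To \emph{solve} \eqref{eq:ipo} means to report that it is infeasible, to report that it is unbounded, or to return an optimal solution. One of these always applies, because $f(\Z^n)$ is discrete. The answer is known in every degree but one.

\begin{theorem}[\cite{DDM} and \cite{Mat,Jones}]\label{th:known}
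There is an algorithm that solves \eqref{eq:ipo} when $\deg f\le2$. There is no algorithm that decides whether a given polynomial of degree four takes a nonpositive value on $\Z^n_+$.
\end{theorem}

Degree three has recently seen much progress. Del Pia \cite{DP} characterized the unbounded instances by thin rays, and Ari, Del Pia, and Hildebrand \cite{ADH} turned this into a test for unboundedness that takes polynomial time in fixed dimension. Problem \eqref{eq:ipo} is solvable in polynomial time for $n=2$ \cite{DHWZ}, and for bounded $\mathcal P$ in every fixed dimension \cite{AH}. For $n=3$ it is NP-hard \cite{Wei,ADH}, and its decision version is in NP although optimal solutions can have exponentially many bits \cite{ADH}. These results leave the following question, which to our knowledge was open for every $n\ge4$.
\begin{quote}\itshape
Is there an algorithm for integer cubic optimization?
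\end{quote}

The difficulty is arithmetic. The form $x_1^3+2x_2^3+4x_3^3-6x_1x_2x_3$ is the norm of $x_1+x_2\sqrt[3]2+x_3\sqrt[3]4$. Its minimum on $\Z^3_+\setminus\{0\}$ is one, and it is attained exactly at the coefficient vectors of the powers of $1+\sqrt[3]2+\sqrt[3]4$. Forms of this kind drive the constructions in \cite{DP,Wei,ADH}. We may add several of them, in separate variables and from different cubic fields, and link the variables by linear constraints. So \eqref{eq:ipo} contains systems of exponential Diophantine equations and inequalities with any number of terms. To handle these, we use the following two statements.

\begin{itemize}
\item[(S)] Given linearly independent linear forms $L_1,\dots,L_N$ in $N$ variables with real algebraic coefficients, and a rational $\epsilon>0$, one can compute a nonzero homogeneous polynomial with integer coefficients that vanishes at every nonzero $x\in\Z^N$ with $|L_1(x)\cdots L_N(x)|\le\norm x^{-\epsilon}$.
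\item[(L)] Logarithms of algebraic numbers that are linearly independent over $\Q$ are algebraically independent.
\end{itemize}

The existence of the polynomial in (S) is Schmidt's Subspace Theorem \cite{Sch}. Its computability follows from the effective form of Vojta's inequality, as we recall in Section~\ref{sec:dioph}. Statement (L) is a special case of Schanuel's conjecture. OpenAI announced proofs of both results in December 2026, with formalizations in Lean \cite{OV,OS}; see \cite{Sko,Ten} for uses of the effective Vojta inequality and \cite[Remark~1]{Law} on Schanuel's conjecture. These proofs have not yet been refereed, and we have not checked them. We therefore display (S) and (L) as hypotheses wherever they are needed. Our results are unconditional to the extent that the two announced theorems are accepted.

\begin{theorem}\label{th:main}
Assume \emph{(S)} and \emph{(L)}. There is an algorithm that solves \eqref{eq:ipo} for every $n$, every rational polyhedron $\mathcal P\subseteq\R^n$, and every rational polynomial $f$ of degree at most three.
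\end{theorem}

Together with Theorem~\ref{th:known}, this completes Table~\ref{tab} and gives the following.

\begin{corollary}
Assume \emph{(S)} and \emph{(L)}. The solvability in nonnegative integers of one polynomial inequality of degree at most $k$ is decidable if and only if $k\le3$. Every feasible and bounded cubic problem \eqref{eq:ipo} has an optimal solution whose size is at most a computable function of the input size.
\end{corollary}

\begin{table}[htbp]
\centering
\caption{Decidability of problem \eqref{eq:ipo}, by degree of $f$.}\label{tab}
\smallskip
\begin{tabular}{@{}ll@{}}
\toprule
Degree & Status\\
\midrule
$\le2$ & decidable \cite{DDM}\\
$3$ & decidable (Theorem~\ref{th:main}, from (S) and (L))\\
$\ge4$ & undecidable \cite{Mat,Jones}\\
\bottomrule
\end{tabular}
\end{table}

We claim no bound on the running time. Also, Theorem~\ref{th:main} concerns inequalities: it does not settle Hilbert's tenth problem for cubic equations.

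One step of the proof is of independent interest. A $\Q$-torus is \emph{anisotropic} if it has no nontrivial character defined over $\Q$. The basic example is the group of elements of norm one in a number field, whose integer points are units.

\begin{theorem}\label{th:torus}
Assume \emph{(S)} and \emph{(L)}. There is an algorithm that, given an anisotropic $\Q$-torus $\T\subseteq\GL_N$ and a semialgebraic set $\Sigma\subseteq\R^{N\times N}$, decides whether $\T(\R)^\circ\cap\GL_N(\Z)$ meets $\Sigma$.
\end{theorem}

The closest earlier result that we know is due to Karimov, Luca, Nieuwveld, Ouaknine, and Worrell \cite{KLNOW}, who decide systems of linear equations and inequalities in the powers of two integers. As they do, we produce solutions of strict inequalities by Kronecker's theorem, and use Diophantine lower bounds to control cancellation.

We now outline the proof of Theorem~\ref{th:main}. We first adapt the projection argument of \cite{DP} from sequences along which $f$ tends to $-\infty$ to sequences along which it stays bounded. This shows that the points of small value lie on finitely many hyperplanes, or near a cone of directions in which $f$ is affine. A far point near this cone lies in a long thin box on which the homogenization of $f$ is bounded. By the Subspace Theorem, either the point lies on one of finitely many further hyperplanes, or a slightly larger box contains a basis of integer vectors. In the second case, the shape of the box gives the cubic form an approximate symmetry, and integrality makes the symmetry exact. We classify these symmetries and find that they come from units in cubic extensions of number fields. This leaves finitely many orbits, which we test by Theorem~\ref{th:torus}.

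Section~\ref{sec:not} fixes the notation. Section~\ref{sec:red} reduces Theorem~\ref{th:main} to Theorem~\ref{th:torus} and two propositions. Section~\ref{sec:dioph} derives the consequences of (S) that we need. Proposition~\ref{prop:cone} is proved in Section~\ref{sec:cone} and Theorem~\ref{th:torus} in Section~\ref{sec:torus}. Proposition~\ref{prop:orbit}, the main step, is proved in Section~\ref{sec:orbit}.

\section{Notation}\label{sec:not}

Semialgebraic sets are defined over the real algebraic numbers. We use exact computation with algebraic numbers and the decidability of the first-order theory of the reals \cite{BPR}. Outside Section~\ref{sec:cone}, the letters $c$ and $C$ and the constants implied by $O(\cdot)$ and $\asymp$ are positive and computable from the fixed data. Likewise, ``large'' means above a computable threshold.

\phead{Cubic forms.}
Let $F[\cdot,\cdot,\cdot]$ be a symmetric trilinear form on $\R^N$, extended to $\C^N$, and write $F(X):=F[X,X,X]$. We call $F$ \emph{nondegenerate} if $F[v,\cdot,\cdot]=0$ implies $v=0$. A vector $v$ is \emph{flat} if $F[v,v,\cdot]=0$, and a subspace $W$ is \emph{flat} if $F[W,W,\cdot]=0$. We set
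\[
\K:=\{d\in\R^N: F[d,\cdot,\cdot]\text{ is positive semidefinite and }F(d)=0\}.
\]

\begin{observation}\label{obs:K}
If $d\in\K$, $a\in\C^N$, and $F[d,a,\bar a]=0$, then $F[d,a,\cdot]=0$. The span of $\K$ is flat.
\end{observation}

\begin{proof}
Write $a=a'+ia''$ with $a',a''$ real. Then $F[d,a,\bar a]=F[d,a',a']+F[d,a'',a'']$, so $a'$ and $a''$ lie in the kernel of the semidefinite form. Taking $a=d$ shows that every $d\in\K$ is flat. For $d,d'\in\K$ we then have $F[d,d',d']=0$, hence $F[d,d',\cdot]=0$.
\end{proof}

The \emph{homogenization} of a polynomial $f$ on $\R^n$ of degree at most three is the form $F$ on $\R^N$, $N=n+1$, with $F((x,1))=f(x)$. We identify a direction $d\in\R^n$ with $(d,0)$.

\phead{Tori.}
Let $\T\subseteq\GL_N$ be an anisotropic $\Q$-torus, split by a Galois number field $K\subset\C$ with group $G$. Let $M$ be its character lattice, and write $t^m$ for the value of $m\in M$ at $t$. For $t\in\T(\Q)$ and $g\in G$ we have $g(t^m)=t^{gm}$. We denote by $\bar m$ the image of $m$ under complex conjugation, and set
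\[
\fa:=\{a\in\operatorname{Hom}(M,\R):\ip{\bar m}{a}=\ip ma\text{ for all }m\in M\}.
\]
We fix a norm on $\fa$. A subspace of $\fa$ is \emph{rational} if it is spanned by elements of $\operatorname{Hom}(M,\Q)$. The map $\Log:\T(\R)^\circ\to\fa$, given by $\ip m{\Log t}=\log|t^m|$, has compact kernel. It has the section $\exp$, given by $(\exp a)^m=e^{\ip ma}$.

Let $\Gamma_\T:=\T(\R)^\circ\cap\GL_N(\Z)$. For $\gamma\in\Gamma_\T$, every $\gamma^m$ is a unit of $K$. By Dirichlet's unit theorem for tori \cite[Chapter~4]{PR}, $\Log\Gamma_\T$ is a lattice of full rank in $\fa$. Enumerating $\Gamma_\T$ until the logarithms span $\fa$ gives a computable bound on the covering radius of this lattice. A bounded search then gives generators of $\Gamma_\T$.

A \emph{proper coset} is a set $\gamma_0\Gamma_{\T'}$, where $\gamma_0\in\Gamma_\T$ and $\T'\subsetneq\T$ is a $\Q$-subtorus. If $\T$ is nontrivial, single points are proper cosets.

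\begin{observation}\label{obs:coset}
Given $m\in M\setminus\{0\}$ and an algebraic number $b$, one can compute finitely many proper cosets that cover $\{\gamma\in\Gamma_\T:\gamma^m=b\}$.
\end{observation}

\begin{proof}
Let $\T'$ be the identity component of the common kernel of the characters $gm$, $g\in G$. If $\gamma^m=b$, then every $\gamma^{gm}$ is a conjugate of $b$. So $\Log\gamma$ is within distance $C$ of the subspace of $\fa$ belonging to $\T'$. Hence $\gamma\in\gamma_0\Gamma_{\T'}$ for some $\gamma_0$ of computably bounded norm.
\end{proof}

\section{From rays to orbits}\label{sec:red}

We use the following result of Del Pia \cite[Propositions~4 and~5]{DP}.

\begin{theorem}[\cite{DP}]\label{th:ray}
A polynomial $f$ of degree at most three is unbounded below on $\Z_+^n$ if and only if there are $z\in\Z^n_+$ and $d\in\R^n_+$ with $f(z+\lambda d)\to-\infty$ as $\lambda\to+\infty$.
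\end{theorem}

Our first proposition supplies a certificate for the bounded case.

\begin{proposition}\label{prop:cone}
Let $n\ge1$ and $\tau\in\Q$. Let $f$ be a rational polynomial of degree at most three that is bounded below on $\Z^n_+$, and let $F$ be its homogenization. There are a finite set $\D\subset\K$ of algebraic vectors and an integer $R\ge1$ with the following property.
\begin{itemize}
\item[$(*)$] If $x\in[1,\infty)^n$, $f(x)\le\tau$, and $|\ell^{\mathsf T}x|\ge R$ for all $\ell\in\Z^n$ with $0<\norm\ell\le R$, then $(x,1)$ is within distance $R$ of $\cone\D$.
\end{itemize}
\end{proposition}

The second describes the integer points of small value near such a cone.

\begin{proposition}\label{prop:orbit}
Assume \emph{(S)}. Let $F$ be a nondegenerate rational cubic form on $\R^N$, let $\D\subset\K$ be a finite set of algebraic vectors, and let $R,\tau\in\Q$. One can compute an anisotropic $\Q$-torus $\T$ preserving $F$, finitely many proper rational subspaces of $\R^N$, and finitely many $\xi\in\Z^N$, with the following property. Every $X\in\Z^N$ with $F(X)\le\tau$ that is within distance $R$ of $\cone\D$ lies in one of the subspaces or in one of the orbits $\Gamma_\T\,\xi$.
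\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We use induction on $n$, the case $n=0$ being trivial. The set $\mathcal P\cap\Z^n$ is a computable finite union of sets $b+\Z_+u_1+\dots+\Z_+u_k$, with linearly independent integer vectors $u_i$ \cite{GS}. So it suffices to minimize $f$ over $\Z^n_+$. By induction, we can solve the restriction of this problem to any rational affine hyperplane.

Suppose first that $f$ is invariant under translation by a nonzero $d\in\Z^n$. We may assume that $d$ has a positive entry. Subtracting $d$ from a feasible point for as long as possible leads to a feasible point with $0\le x_i<d_i$ for some $i$. So finitely many hyperplanes suffice.

Otherwise, one of the homogenizations $F$ and $F+X_N^3$ of $f$ and $f+1$ is nondegenerate. Indeed, suppose that $v$ and $v'$ are nonzero rational vectors in their respective radicals. Since $f$ has no invariant direction, $v_N\ne0$ and $v'_N\ne0$. But $0=F[v',v,e_N]+v_N'v_N=v_N'v_N$. So we may assume that $F$ is nondegenerate.

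Let $\tau:=f(0)$. We run two searches in parallel. The first looks for $z\in\Z^n_+$ that admits a direction $d$ as in Theorem~\ref{th:ray}. The second looks for $\D\subset\K$ and $R$ satisfying $(*)$. Each candidate is tested in the theory of the reals. By Theorem~\ref{th:ray} and Proposition~\ref{prop:cone}, at least one search stops. If the first does, the problem is unbounded.

If the second does, we apply Proposition~\ref{prop:orbit}. A proper rational subspace of $\R^N$ meets $\{X_N=1\}$ in a subset of a rational affine hyperplane of $\R^n$. So every $x\in\Z^n_+$ with $f(x)\le\tau$ lies on one of finitely many known hyperplanes, or $(x,1)$ lies in one of finitely many known orbits. We solve the problem on each hyperplane. For each orbit we decide, by Theorem~\ref{th:torus}, whether some $\gamma\in\Gamma_\T$ satisfies $\gamma\xi\ge0$ and $(\gamma\xi)_N=1$, and if so we find one by enumeration. The form $F$ is constant on each orbit. Hence either the problem is unbounded on one of the hyperplanes, or the best of the points found is optimal.
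\end{proof}

\section{Diophantine lemmas}\label{sec:dioph}

We first recall why (S) follows from Vojta's inequality over $\Q$ \cite{Voj}. Let $Y$ be a smooth projective variety over $\Q$, $D$ a simple normal crossings divisor, $H$ an ample divisor, and $\epsilon>0$. The inequality states that
\[
m_\infty(D,y)+h_{K_Y}(y)\le\epsilon\,h_H(y)+C\qquad\text{for all }y\in Y(\Q)\setminus Z,
\]
for some proper closed subset $Z$. It is weaker than the version with truncated counting function. The effective form states that $Z$ and $C$ can be computed.

Let $\pi:Y\to\mathbb P^{N-1}$ be a log resolution over $\Q$ of the union of all conjugates of the hyperplanes $L_i=0$. Let $D$ be the reduced preimage of this union, together with the exceptional locus, and let $J:=K_Y-\pi^*K_{\mathbb P^{N-1}}\ge0$. The pullback of $d\log(L_2/L_1)\wedge\dots\wedge d\log(L_N/L_1)$ has at most simple poles along $D$. Therefore $\pi^*\sum_i\{L_i=0\}\le D+J$. For primitive $x$ outside a computable hypersurface, and $y=\pi^{-1}(x)$, we get
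\[
\log\frac{\norm x^N}{|L_1(x)\cdots L_N(x)|}\le m_\infty(D,y)+h_J(y)+C\le(N+C\epsilon)\log\norm x+C',
\]
where $C$ does not depend on $\epsilon$. This gives (S), after enlarging the hypersurface to contain finitely many points of small height.

The next two lemmas are classical apart from computability. The first follows Schmidt's own deduction \cite[Chapters~IV and~VI]{Sch}, and the second follows Evertse \cite{Eve}. We give the proofs because (S) provides only a hypersurface. Given forms $L_1,\dots,L_N$, a \emph{box} is a set $\{x:|L_i(x)|\le r_i\text{ for all }i\}$, and the $r_i$ are its \emph{radii}.

\begin{lemma}\label{lem:box}
Assume \emph{(S)}. Given $L_1,\dots,L_N$ and $\epsilon$ as in \emph{(S)}, one can compute a finite family $\mathcal S$ of proper rational subspaces such that the following holds for large $A$. If $\B$ is a box with radii in $[A^{-1},A]$, then either $A^\epsilon\B$ contains $N$ linearly independent integer points, or $\B\cap\Z^N$ is contained in a single member of $\mathcal S$.
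\end{lemma}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_N$ be the successive minima of $\B$, attained at $b_1,\dots,b_N$, and let $S_k:=\spn(b_1,\dots,b_k)$. We include $\{0\}$ in $\mathcal S$, so we may assume $\lambda_1\le1$ and $\lambda_N>A^\epsilon$. Then $\B\cap\Z^N\subseteq S_k$ for some $k$ with $\lambda_{k+1}\ge A^{\epsilon/N}\lambda_k$. It therefore suffices, given $\eta>0$, to compute a finite family that contains $S_k$ whenever $\lambda_{k+1}\ge A^\eta\lambda_k$ and $A$ is large.

Let $k=N-1$. We use Davenport's lemma \cite[Chapter~IV]{Sch}. It gives a permutation $\pi$ such that the box $\B'$ with radii $r_i\min\{\lambda_{\pi(i)},\lambda_{N-1}\}$ has its first $N-1$ minima $\asymp1$, while $c(\lambda_N/\lambda_{N-1})\B'$ has no integer point outside $S_{N-1}$. So $C\B'$ contains $N-1$ independent integer points of $S_{N-1}$. By Minkowski's second theorem, $\vol\B'\le CA^{-\eta}$. Also, all points of $\B'$ have norm $O(A^2)$.

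Let $\Psi$ be the polynomial given by (S) for the exponent $\eta/3$. Every nonzero combination $x$ of our $N-1$ points with coefficients in $\{0,\dots,\deg\Psi\}$ satisfies $\prod_i|L_i(x)|\le CA^{-\eta}\le\norm x^{-\eta/3}$. So $\Psi$ vanishes on this grid, and hence on $S_{N-1}$. Thus $S_{N-1}$ is the zero set of a linear factor of $\Psi$.

For general $k$, consider the box in $\bigwedge^{N-k}\R^N$ with forms $\bigwedge_{i\in I}L_i$ and radii $\prod_{i\in I}r_i$. By Mahler's theorem on compound bodies \cite[Chapter~IV]{Sch}, its minima are the products $\prod_{i\in I}\lambda_i$ up to constants. They are attained, up to constants, at the vectors $b_I:=\bigwedge_{i\in I}b_i$. The ratio of the last two is $\asymp\lambda_{k+1}/\lambda_k$. By the previous case, the hyperplane spanned by the $b_I$ with $I\ne\{k+1,\dots,N\}$ belongs to a computable finite family. This hyperplane is $\{\omega:\omega\wedge b_1\wedge\dots\wedge b_k=0\}$, and it determines $S_k$.
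\end{proof}

\begin{lemma}\label{lem:unit}
Assume \emph{(S)}. Let $\T$ be a nontrivial anisotropic $\Q$-torus, and let $\epsilon>0$ be rational. Let $p(t)=\sum_{m\in I}b_mt^m$, where $I\subset M$ is finite and nonempty and the $b_m$ are nonzero algebraic numbers. One can compute finitely many proper cosets such that every $\gamma\in\Gamma_\T$ outside them satisfies
\[
|p(\gamma)|\ge e^{-\epsilon\norm{\Log\gamma}}\max_{m\in I}|\gamma^m|.
\]
\end{lemma}

\begin{proof}
Let $K'\supseteq K$ be a number field containing the $b_m$. Fix a linear form $\ell$ on $(K')^k$ with nonzero coefficients, an embedding $\sigma_0$ of $K'$, and $0<\eta\le1$. Consider the vectors $u$ of $k$ units such that, for some large $A$, all conjugates of all $u_i$ have absolute value in $[A^{-1},A]$ and
\begin{equation}\label{eq:cancel}
|\sigma_0\ell(u)|\le A^{-\eta}\max_i|\sigma_0u_i|.
\end{equation}
We show that they lie in finitely many computable proper $K'$-subspaces.

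Identify $\mathcal O_{K'}^k$ with $\Z^{N'}$. Take the box whose forms are the real and imaginary parts of the $\sigma x_i$, with radii $|\sigma u_i|$, where $\sigma$ runs over the archimedean places. We make one change: for the index $i$ attaining the maximum in \eqref{eq:cancel}, replace $\sigma_0x_i$ by $\sigma_0\ell(x)$, with radius $A^{-\eta}|\sigma_0u_i|$. Since the $u_i$ are units, the volume is $O(A^{-\eta})$. A constant multiple of the box contains $\omega u$ for every $\omega$ in a fixed integral basis of $K'$. Apply Lemma~\ref{lem:box} to this multiple, with $A^2$ in place of $A$ and with exponent $\eta/(4N')$. The volume excludes the first alternative. So $K'u$ lies in a member of $\mathcal S$, and $u$ lies in the largest $K'$-subspace of that member, as required.

Apply this to $u=(\gamma^m)_{m\in I}$ and $A=e^{C\norm{\Log\gamma}}$. If $\gamma$ violates the inequality of the lemma, then it belongs to a computable finite set, or it satisfies one of finitely many computable nontrivial equations $\sum_{m\in I}b_m'\gamma^m=0$ over $K'$.

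It remains to cover the solutions of an equation with $k$ nonzero terms. We use induction on $k$. For $k=1$ there are none, and for $k=2$ we use Observation~\ref{obs:coset}. For $k\ge3$, divide by one monomial to write the equation as $\sum_ib_i'u_i=0$ with $u_1=1$. Let $A:=\max_{\sigma,i,j}|\sigma(u_i/u_j)|$. If $A$ is not large, then $u_2$ takes one of finitely many values, and Observation~\ref{obs:coset} applies. Otherwise choose $\sigma_0$ and $j$ with $|\sigma_0u_j|=A^{-1}\max_i|\sigma_0u_i|$. The remaining $k-1$ terms satisfy \eqref{eq:cancel} with $\eta=1/2$. So $\gamma$ satisfies one of finitely many equations with fewer terms.
\end{proof}

\section{Proof of Proposition~\ref{prop:cone}}\label{sec:cone}

This section uses neither (S) nor (L), and its constants need not be computable. The proof of Claim~\ref{cl:descent} adapts the iterated projection of \cite[Section~6]{DP}.

Call a sequence $x^j\in[1,\infty)^n$ \emph{generic} if $|\ell^{\mathsf T}x^j|\to\infty$ for every nonzero $\ell\in\Z^n$. Call a subspace $W\subseteq\R^n$ \emph{full} if it contains a strictly positive vector and lies in no rational hyperplane. If a generic sequence stays within bounded distance of $W$, then $W$ is full. If $W$ is full, then $\Z^n_++W=\Z^n+W$ is dense in $\R^n$ by Kronecker's theorem. Hence:
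\begin{equation}\label{eq:full}
\text{a polynomial that is invariant under a full subspace and is $\ge0$ on $\Z^n_+$ is $\ge0$ on $\R^n$.}
\end{equation}

Next, let $p$ have degree at most $k\in\{2,3\}$ and be bounded below on $\Z^n_+$. Round each coordinate of $x\in\R^n_+$ at random to an adjacent integer, preserving its mean. In the Taylor expansion of $p$ at $x$, the linear term has mean zero. Therefore
\begin{equation}\label{eq:round}
p(x)\ge-C(1+\norm x)^{k-2}\qquad\text{for all }x\in\R^n_+.
\end{equation}

\begin{claim}\label{cl:quad}
If $q$ is a real polynomial of degree at most two that is nonnegative on $\Z^n_+$, and $x^j$ is generic, then $q(x^j)\ge0$ for all but finitely many $j$.
\end{claim}

\begin{cpf}
Otherwise, pass to a subsequence with $q(x^j)<0$. By \eqref{eq:round}, $q(x^j\pm e_i)\ge-C$, so $\nabla q(x^j)$ is bounded. Hence $x^j=w^j+O(1)$, with $w^j$ in the kernel $W$ of the Hessian. So $W$ is full, and all coordinates of $w^j$ tend to $+\infty$. There is $b$ with $q(x+w)=q(x)+b^{\mathsf T}w$ for all $w\in W$, and $b^{\mathsf T}w^j$ is bounded above. Suppose that $b^{\mathsf T}w<0$ for some $w\in W$. Choose $t_j\to+\infty$ with $w^j+t_jw\ge0$. Then $q(w^j+t_jw)\to-\infty$, contradicting \eqref{eq:round}. So $q$ is invariant under $W$, and \eqref{eq:full} contradicts $q(x^j)<0$.
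\end{cpf}

\begin{claim}\label{cl:flat}
If $z^j\in[1,\infty)^n$, $f(z^j)\le\tau$, $\norm{z^j}\to\infty$, and $z^j/\norm{z^j}\to d$, then $d$ is flat.
\end{claim}

\begin{cpf}
By \eqref{eq:round}, homogeneity, and continuity, $F(X)\ge-CX_N^2\norm X$ on $\R^N_+$. Let $Z:=(z^j,1)$. For every $i\le N$ the points $Z\pm e_i$ are nonnegative, so
\[
-C\norm Z\le F(Z\pm e_i)\le\tau\pm3F[Z,Z,e_i]+C\norm Z.
\]
Thus $F[Z,Z,e_i]=O(\norm Z)$. Divide by $\norm Z^2$ and pass to the limit.
\end{cpf}

For a flat $d\in\R^n_+$ we have
\[
f(x+\lambda d)=f(x)+\lambda q_d(x),\qquad\text{where }q_d(x):=3F[d,(x,1),(x,1)].
\]
By Theorem~\ref{th:ray}, $q_d$ is nonnegative on $\Z^n_+$. It is invariant under every flat subspace of $\R^n$ that contains $d$.

\begin{claim}\label{cl:descent}
Let $x^j$ be generic with $f(x^j)\le\tau$. There are $d_1,\dots,d_k\in\R^n_+$ spanning a flat subspace such that a subsequence of $x^j$ stays within bounded distance of $\cone(d_1,\dots,d_k)$.
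\end{claim}

\begin{cpf}
Starting from $k=0$, we maintain a decomposition $x^j=z^j+\sum_{a\le k}A_a^jd_a$ with the following properties: the $d_a\ge0$ span a flat subspace, $A_a^j>0$, $z^j\in[1,\infty)^n$, $\norm{z^j}=o(A_a^j)$ for every $a$, and $k$ fixed coordinates of $z^j$ equal one. If $z^j$ is bounded we are done. Otherwise pass to a subsequence with $\norm{z^j}\to\infty$ and $z^j/\norm{z^j}\to d$.

By Claim~\ref{cl:quad} we may assume $q_{d_a}(x^j)\ge0$ for all $a$ and $j$. So for $0\le\lambda_a\le A^j_a$,
\[
f\Big(z^j+\sum_a\lambda_ad_a\Big)=f(x^j)-\sum_a(A_a^j-\lambda_a)q_{d_a}(x^j)\le\tau.
\]
Claim~\ref{cl:flat}, applied to $z^j$ and to $z^j+\norm{z^j}d_a$, shows that $d$ and $d+d_a$ are flat. Hence $d_1,\dots,d_k,d$ span a flat subspace.

Let $d_{k+1}:=d$ and $A^j_{k+1}:=\min\{(z^j_i-1)/d_i:d_i>0\}$. Then $A^j_{k+1}/\norm{z^j}\to1$, so the new remainder $z^j-A^j_{k+1}d$ is $o(\norm{z^j})$. It lies in $[1,\infty)^n$. The $k$ fixed coordinates are unchanged, because $d$ vanishes on them. Along a subsequence, one more fixed coordinate equals one. So the process stops after at most $n$ steps.
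\end{cpf}

We now choose $\D$. Let $\K_0:=\K\cap(\R^n_+\times\{0\})$ and $W_0:=\spn\K_0$. This subspace is flat by Observation~\ref{obs:K}. It is first-order definable over $\Q$, so it has an algebraic basis. If $\K_0=W_0\cap\R^n_+$, let $\D$ be a finite set of algebraic generators of this polyhedral cone. Otherwise let $\D:=\emptyset$.

Suppose that $(*)$ fails for every $R$. The counterexamples form a generic sequence $x^j$ with $f(x^j)\le\tau$ whose distance from $\cone\D$ tends to infinity. Take $d_1,\dots,d_k$ from Claim~\ref{cl:descent}. Their span is full and flat. If $W$ is any full flat subspace and $d\in W\cap\R^n_+$, then $q_d\ge0$ on $\R^n$ by \eqref{eq:full}, and so $d\in\K_0$. Applied to the span of the $d_a$, this shows that $d_a\in\K_0$. Thus $W_0$ is full. Applied to $W_0$, it shows that $\K_0=W_0\cap\R^n_+=\cone\D$. So a subsequence of $x^j$ stays within bounded distance of $\cone\D$, a contradiction.\qed

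\section{Proof of Theorem~\ref{th:torus}}\label{sec:torus}

The following lemma is the only place where (L) is used.

\begin{lemma}\label{lem:dense}
Assume \emph{(L)}. Let $\T$ be an anisotropic $\Q$-torus and let $S\subseteq\fa$ be a rational subspace. If $\exp S$ lies in no proper $\Q$-subtorus, then $(\exp S)\Gamma_\T$ is dense in $\T(\R)^\circ$.
\end{lemma}

\begin{proof}
Since $S$ is rational, the hypothesis says that
\begin{equation}\label{eq:generate}
\text{if }\varphi\in M\otimes\R\text{ and }\ip{g\varphi}{s}=0\text{ for all }g\in G\text{ and }s\in S,\text{ then }\varphi=0.
\end{equation}
Let $\chi$ be a continuous character of $\T(\R)^\circ$ that is trivial on $\exp S$ and on $\Gamma_\T$. We must show that $\chi$ is trivial. Let $\mathsf e\in\Q[G]$ be the average of the identity and complex conjugation. Since $\T(\R)^\circ$ is the product of $\exp\fa$ and a compact torus, we can write
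\[
\chi(t)=e^{2\pi i\ip\varphi{\Log t}}\,t^m/|t^m|,\qquad\varphi\in\mathsf e(M\otimes\R),\quad m\in M.
\]
Triviality on $\exp S$ gives $\ip\varphi S=0$.

Let $\mathcal U:=\mathcal O_K^\times\otimes\Q$. The map $v\mapsto\log|v|$ factors through $\mathsf e$, and it identifies $\mathsf e\,\mathcal U$ with a $\Q$-space $\mathcal L^+$ of real logarithms. Let $\mathcal L^-$ be the $\Q$-span of $2\pi i$ and of the logarithms of $v/\bar v$, for $v\in\mathcal O_K^\times$. Its elements are purely imaginary. By (L), a basis of $\mathcal L^+\oplus\mathcal L^-$ is algebraically independent. Let $\mathbb F$ be the field it generates. Triviality of $\chi$ on $\Gamma_\T$ gives
\begin{equation}\label{eq:phi}
\ip\varphi{\Log\gamma}\in\Z-\frac{\arg\gamma^m}{2\pi}\subset\Q(\mathcal L^-)\qquad\text{for all }\gamma\in\Gamma_\T.
\end{equation}
Since $\Log\Gamma_\T$ spans $\fa$, the coordinates of $\varphi$ in a basis of $\mathsf e(M\otimes\Q)$ lie in $\mathbb F$.

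Let $u$ be an invertible element of the algebra $\mathsf e\,\Q[G]\,\mathsf e$. It acts bijectively on $\mathsf e\,\mathcal U\cong\mathcal L^+$. By algebraic independence, this action extends to a field automorphism $\theta$ of $\mathbb F$ that fixes $\mathcal L^-$ pointwise. By construction, $\theta\ip{m'}{\Log\gamma}=\ip{um'}{\Log\gamma}$ for all $m'\in M\otimes\Q$. Applying $\theta$ to \eqref{eq:phi} gives $\ip{u\,\theta(\varphi)}{\Log\gamma}=\ip\varphi{\Log\gamma}$ for all $\gamma$. Hence $\theta(\varphi)=u^{-1}\varphi$.

For rational $s\in S$, we apply $\theta$ to $\ip\varphi s=0$ and obtain $\ip{u^{-1}\varphi}s=0$. The invertible elements span the algebra, so $\ip{g\varphi}s=\ip{\mathsf eg\mathsf e\varphi}s=0$ for all $g\in G$. By \eqref{eq:generate}, $\varphi=0$.

Now $\gamma^m>0$, so $\gamma^{m-\bar m}=1$ for all $\gamma\in\Gamma_\T$. The same holds for every conjugate of $m-\bar m$, so these conjugates vanish on $\fa$. By \eqref{eq:generate}, $m=\bar m$. Then $t^m>0$ on $\T(\R)^\circ$, and $\chi$ is trivial.
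\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:torus}]
We use induction on $\dim\T$, and write $\Gamma:=\Gamma_\T$. If $\fa=0$, then $\Gamma$ is finite and we enumerate it. Otherwise, by induction, we can decide whether a proper coset meets a given semialgebraic set.

On $\T(\R)$, the set $\Sigma$ is described by a Boolean formula in the signs of finitely many nonzero real-valued functions $p(t)=\sum_mb_mt^m$ with algebraic coefficients. Partition $\fa\setminus\{0\}$ into \emph{cells} according to the signs of $\ip{m-m'}\cdot$, where $m$ and $m'$ occur in the same $p$. Each cell $\Delta$ is open in its span $S_\Delta$, which is a nonzero rational subspace. Let $p_\Delta$ be the sum of the terms of $p$ for which $\ip ms$ is largest when $s\in\Delta$. It is real-valued on $\T(\R)$.

Let $\Sigma_\Delta$ be the open set of $t\in\T(\R)^\circ$ at which all $p_\Delta(t)$ are nonzero and have signs satisfying the formula. Let $\T_\Delta$ be the smallest $\Q$-subtorus containing $\exp S_\Delta$. It is cut out by the characters all of whose conjugates vanish on $S_\Delta$. Finally, let $\Sigma'_\Delta:=\Sigma_\Delta\cdot\T_\Delta(\R)^\circ$, a semialgebraic set.

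We can decide whether $\Gamma$ meets $\Sigma'_\Delta$. Choose a $\Q$-subtorus $\T'$ with $\T=\T'\T_\Delta$ and $\T'\cap\T_\Delta$ finite. It is proper. The group $\Gamma$ is a computable finite union of sets $\gamma_0\Gamma_{\T'}\Gamma_{\T_\Delta}$, and $\Sigma'_\Delta$ is invariant under $\Gamma_{\T_\Delta}$. So it suffices to test the proper cosets $\gamma_0\Gamma_{\T'}$. We do this for every cell.

\phead{Case 1: $\Gamma$ meets some $\Sigma'_\Delta$.}
We show that $\Gamma$ meets $\Sigma$. Write $\gamma_0=th$ with $\gamma_0\in\Gamma$, $t\in\Sigma_\Delta$, and $h\in\T_\Delta(\R)^\circ$. By Lemma~\ref{lem:dense}, no nontrivial character of the compact group $\T_\Delta(\R)^\circ/\Gamma_{\T_\Delta}$ is trivial on $\exp S_\Delta$. There are countably many characters, so we can choose $s\in\Delta$ such that none of them is trivial on $\exp(\R s)$. By Kronecker's theorem, there are $\lambda_j\to+\infty$ and $\gamma_j\in\Gamma_{\T_\Delta}$ with $h\gamma_j=z_j\exp(\lambda_js)$ and $z_j\to1$. Then $\gamma_0\gamma_j=tz_j\exp(\lambda_js)$. For all sufficiently large $j$, each $p(\gamma_0\gamma_j)$ has the sign of $p_\Delta(t)$. So $\gamma_0\gamma_j\in\Sigma$.

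\phead{Case 2: $\Gamma$ meets no $\Sigma'_\Delta$.}
For a cell $\Delta$, consider the inequalities $\ip{m-m'}a>0$, where, for some $p$, the character $m$ occurs in $p_\Delta$ and $m'$ occurs in $p-p_\Delta$. They define an open cone containing $\Delta$. These cones cover the unit sphere of $\fa$. By compactness, there is a rational $\kappa>0$ such that every $a\ne0$ satisfies all the inequalities $\ip{m-m'}a\ge\kappa\norm a$ of some cell. We can find $\kappa$ by search.

Apply Lemma~\ref{lem:unit} to every $p_\Delta$, with $\epsilon=\kappa/2$. Let $\gamma\in\Gamma$ lie outside the resulting cosets, with $\norm{\Log\gamma}$ large, and take the cell $\Delta$ just described for $a=\Log\gamma$. Then $|p(\gamma)-p_\Delta(\gamma)|<|p_\Delta(\gamma)|$ for every $p$. So $\gamma\in\Sigma$ would imply $\gamma\in\Sigma_\Delta\subseteq\Sigma_\Delta'$, which is excluded. Hence $\Gamma\cap\Sigma$ is contained in a computable finite union of proper cosets, and we test each of them.
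\end{proof}

\section{Proof of Proposition~\ref{prop:orbit}}\label{sec:orbit}

The proof has three stages. In the first, we study certain direct summands of $F$ and build $\T$ from them. In the second, we use $\Gamma_\T$ to move a given point into a box that has been shortened along each of these summands. In the third, we show that if the shortened box is still long and its integer points span $\R^N$, then it could have been shortened further. We scale $F$ and $\tau$ so that $F[\cdot,\cdot,\cdot]$ has integer coefficients.

\phead{Stage 1: summands and symmetries.}
A subspace $B$ of $\R^N$ or $\C^N$ is a \emph{summand} if it has a complement $B'$ with $F[B,B',\cdot]=0$. We recall Harrison's description of summands \cite{Har}. The linear maps $\pi$ with $F[\pi a,b,c]=F[a,\pi b,c]$ for all $a,b,c$ form a commutative algebra defined over $\Q$, and the summands are the images of its idempotents. So $\C^N$ is the direct sum of its indecomposable summands, which we call \emph{components}, and every complex summand is a sum of components. The components are computable, and $\operatorname{Gal}(\overline\Q/\Q)$ permutes them. A \emph{block} is the set of real points of a component that is stable under complex conjugation.

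A \emph{derivation} is a linear map $\delta$ for which the trilinear form
\[
(\delta F)[a,b,c]:=F[\delta a,b,c]+F[a,\delta b,c]+F[a,b,\delta c]
\]
is zero. The derivations form a space defined over $\Q$. We use two facts about them.

First, a derivation preserves every summand $B$. Indeed, if $a\in B$ and $b,c\in B'$, then $F[\delta a,b,c]=0$, so the $B'$-part of $\delta a$ is zero by nondegeneracy.

Second, $F$ vanishes on a triple of generalized eigenspaces of a derivation unless the three eigenvalues sum to zero.

\begin{claim}\label{cl:block}
Every $d\in\K$ is a sum of vectors of $\K$, each lying in a block.
\end{claim}

\begin{cpf}
If $a$ lies in a component that is not stable under conjugation, then $F[d,a,\bar a]=0$. So $F[d,a,\cdot]=0$ by Observation~\ref{obs:K}, and $d$ has zero projection on that component. If $\pi$ is the projection on a block, then $F[\pi d,a,a]=F[d,\pi a,\pi a]\ge0$ for real $a$, and $F(\pi d)=F[d,d,\pi d]=0$.
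\end{cpf}

Call a nonzero real summand $B$ \emph{positive} if $B=W\oplus U$, where $W$ is flat, $F[U,U,U]=0$, and $F[w_0,\cdot,\cdot]$ is positive definite on $U$ for some $w_0\in W$. Then $w_0\in\K$. The map $\delta$ that equals $2$ on $W$, $-1$ on $U$, and $0$ on $B'$ is a derivation. If $w+u$ is flat, with $w\in W$ and $u\in U$, then $F[w_0,u,u]=0$ and so $u=0$. Hence $W$ is the set of all flat vectors of $B$, and we denote it by $W_B$.

\begin{claim}\label{cl:positive}
A positive summand $B$ is a direct sum of positive blocks, and $W_B$ is the sum of their flat subspaces.
\end{claim}

\begin{cpf}
A component of $B\otimes\C$ that is not stable under conjugation would lie in the kernel of $F[w_0,\cdot,\cdot]$, as in Claim~\ref{cl:block}. It would then lie in $W\otimes\C$, so $F$ would vanish on it, contradicting nondegeneracy. Each block $B_1\subseteq B$ is preserved by $\delta$, so $B_1=(W\cap B_1)\oplus(U\cap B_1)$. The projection of $w_0$ shows that $B_1$ is positive.
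\end{cpf}

The positive blocks can be recognized in the theory of the reals, and $U$ and $\delta$ can be chosen algebraic. In the next claim we identify real subspaces with their complexifications, and ``conjugate'' means Galois conjugate.

\begin{claim}\label{cl:three}
Let $B$ be a positive block and $W:=W_B$. One of the following holds.
\begin{itemize}
\item[(i)] The conjugates of $W$ span a rational flat subspace.
\item[(ii)] Exactly three conjugates $W,W',\overline{W'}$ of $W$ lie in $B$, and $B=W\oplus W'\oplus\overline{W'}$.
\end{itemize}
\end{claim}

\begin{cpf}
If $W$ is its only conjugate in $B$, then distinct conjugates lie in distinct components, and (i) holds. So assume that there are others. From now on we consider only the conjugates that lie in $B$. They are flat, and the stabilizer of $B$ in the Galois group permutes them transitively. Each conjugate $W'$ comes with a derivation $\delta'$, conjugate to $\delta$, that acts as $2$ on $W'$ and as $-1$ on $B/W'$.

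Every real derivation generates automorphisms of $F$ that preserve $B$, so it preserves the set $W$ of real flat vectors of $B$. Since the space of derivations is defined over $\Q$, \emph{every derivation preserves every conjugate of $W$}.

Let $W'\ne W$ be a conjugate. The form $F[w_0,\cdot,\cdot]$ vanishes on $W+W'$. The space $(W+W')\cap(W+\overline{W'})$ is stable under complex conjugation, so positive definiteness gives
\begin{equation}\label{eq:cap}
(W+W')\cap(W+\overline{W'})=W.
\end{equation}
In particular, $\overline{W'}\ne W'$ and $W'\cap\overline{W'}\subseteq W\cap W'$. We show that
\begin{equation}\label{eq:split}
W'\cap\overline{W'}=W\cap W'\quad\Longrightarrow\quad B=W\oplus W'\oplus\overline{W'}.
\end{equation}

Under the hypothesis, the three pairwise intersections are one space $I$. Let $V:=W+W'+\overline{W'}$. By \eqref{eq:cap}, $V/I$ is the direct sum of $W/I$, $W'/I$, and $\overline{W'}/I$. On each of these, one of $\delta,\delta',\overline{\delta'}$ acts as $2$ and the other two act as $-1$. So the derivation $\delta+\delta'+\overline{\delta'}$ acts as $6$ on $I$, as $0$ on $V/I$, and as $-3$ on $B/V$. The only triples of these eigenvalues with sum zero are $(0,0,0)$ and $(6,-3,-3)$. Hence the generalized kernel of this derivation in $B$ is a summand. It is nonzero because $V\ne I$, so it equals $B$. Thus $I=0$ and $V=B$, which proves \eqref{eq:split}.

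Next we show that distinct conjugates intersect trivially. Otherwise take a pair whose intersection is nonzero and of least dimension. By transitivity we may take it to be $W,W'$. By \eqref{eq:split}, $W'\cap\overline{W'}$ is strictly smaller than $W\cap W'$, so it is zero. Move $W'$ to $W$ by a Galois automorphism, apply \eqref{eq:split} to the image of $\overline{W'}$, and move back. This gives $B=W'\oplus\overline{W'}\oplus W''$ for a third conjugate $W''$. The real map $\delta'+\overline{\delta'}$ acts on these three spaces as $1$, $1$, and $-2$. So $W''$ is stable under complex conjugation, and hence $W''=W$. This contradicts $W\cap W'\ne0$.

Now \eqref{eq:split} gives $B=W\oplus W'\oplus\overline{W'}$ for any conjugate $W'\ne W$. The maps $\delta$ and $\delta'$ act on the three spaces as $(2,-1,-1)$ and $(-1,2,-1)$. Any conjugate is invariant under both maps, so it meets one of the three spaces nontrivially, and therefore equals it.
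\end{cpf}

We call $B$ a \emph{Pell block} in case (ii). Every component conjugate to a Pell block $B$ is then the direct sum of a \emph{triple} of conjugates of $W_B$. This triple does not depend on $B$. Indeed, suppose that the component is itself a Pell block $B_1$. Complex conjugation fixes one member of the triple. That member is real and flat, of dimension $\frac13\dim B_1$, so it equals $W_{B_1}$.

Let $\T$ be the group of linear maps that act by a scalar on each member of each triple, with product one in each triple, and as the identity on all other components. This is a torus, and it is defined over $\Q$ because the Galois group permutes the triples and their members. It preserves $F$, because the members of a triple are flat. It is anisotropic, because the Galois orbit of a member of a triple is a union of whole triples. Write $\Gamma:=\Gamma_\T$.

\begin{claim}\label{cl:eigen}
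If $d\in\K\setminus\{0\}$ lies in a block, then $d$ is an eigenvector of every element of $\T$.
\end{claim}

\begin{cpf}
We may assume that the block carries a triple $W_1,W_2,W_3$, with $W_1$ stable under complex conjugation. Write $d=w_1+w_2+w_3$ accordingly. By Observation~\ref{obs:K}, $F[d,W_1,\cdot]=0$. Hence $F[w_2,W_1,W_3]=0$, and since the $W_i$ are flat, $F[w_2,\cdot,\cdot]=0$. So $w_2=0$, and likewise $w_3=0$.
\end{cpf}

\phead{Stage 2: shortening the box.}
By Claim~\ref{cl:block} and Carath\'eodory's theorem, after enlarging $R$ it suffices to treat the integer points
\[
X=\sum_{i=1}^sA_id_i+y,\qquad A_i\ge1,\quad\norm y\le R,\quad F(X)\le\tau.
\]
Here $d_1,\dots,d_s\in\K$ are fixed, algebraic, and linearly independent, and each lies in a block. We may assume $s\ge1$. Put $Q_i(z):=F[d_i,z,z]$ and
\[
\E(A_1,\dots,A_s):=\Big\{\sum_ia_id_i+z:\ |a_i|\le A_i,\ \norm z\le1,\ \sum_iA_iQ_i(z)\le1\Big\}.
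\]
The $d_i$ span a flat subspace, so $F(X)=F(y)+3\sum_iA_iQ_i(y)$. Hence $X\in C\E(A_1,\dots,A_s)$. If $t\in\T(\R)$ and $td_i=\chi_id_i$, then $Q_i(tz)=\chi_i^{-1}Q_i(z)$. So, by Claim~\ref{cl:eigen}, the elements of a fixed compact subset of $\T(\R)$ map every set $\E(\cdot)$ into a constant multiple of itself.

Call a Pell block $B=W_B\oplus U_B$ \emph{filled} if the $d_i$ that lie in $B$ span $W_B$. In that case, put $\mu_B:=\min\{A_i:d_i\in B\}$. The form $\sum_{d_i\in B}Q_i$ is positive definite on $U_B$. Therefore every $z$ in the definition of $\E$ has $U_B$-part of norm $O(\mu_B^{-1/2})$.

Let $t\in\T(\R)^\circ$ act as $\mu_B^{-1}$ on $W_B$ and as $\mu_B^{1/2}$ on $U_B$ for each filled block $B$, and as the identity on the other components. Put $A_i':=A_i/\mu_B$ if $d_i$ lies in a filled block $B$, and $A'_i:=A_i$ otherwise. Then $\norm{tz}=O(1)$ and $A_i'Q_i(tz)=A_iQ_i(z)$. So $tX\in C\E(A'_1,\dots,A'_s)$.

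By Dirichlet's theorem, there is $\gamma\in\Gamma$ with $\gamma t^{-1}$ in a computable compact set. Let $\xi:=\gamma X\in\Z^N$. Fix a finite set $\Phi\subseteq\Gamma$ with the same linear span as $\Gamma$, and containing the identity. Renaming $A_i'$ as $A_i$, we have $A_i\ge1$ and
\begin{align}
&\Phi\xi\subseteq C\E(A_1,\dots,A_s),\label{eq:in}\\
&\min\{A_i:d_i\in B\}=1\quad\text{for every filled Pell block }B.\label{eq:short}
\end{align}

There are finitely many orderings of the $A_i$, so we may assume $A:=A_1\ge\dots\ge A_s$. Put $A_{s+1}:=1$. Let $Z_0:=\R^N$, and let $Z_i$ be the common kernel of $Q_1,\dots,Q_i$. Choose algebraic subspaces with
\[
Z_{i-1}=U_i\oplus Z_i,\qquad Z_s=\spn(d_1,\dots,d_s)\oplus V_0,
\]
and fix algebraic bases of the $U_i$ and of $V_0$. Together with the $d_i$, they form a basis of $\R^N$. In this basis, let $\B$ be the box with radius $A_i$ along $d_i$, radius $A_i^{-1/2}$ along $U_i$, and radius one along $V_0$.

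Write $z_h$ for the $U_h$-part of $z$. We have $(Q_1+\dots+Q_i)(z)\asymp\sum_{h\le i}\norm{z_h}^2$. Summation by parts gives, for every $j\le s$,
\begin{equation}\label{eq:abel}
\sum_{i\le j}A_iQ_i(z)\asymp\sum_{i\le j}A_i\norm{z_i}^2.
\end{equation}
So \eqref{eq:in} implies $\Phi\xi\subseteq C\B$. Let $\epsilon:=1/(24N^3)$.

\begin{claim}\label{cl:key}
If $A$ is large, then $A^\epsilon\B$ does not contain $N$ linearly independent integer points.
\end{claim}

This claim implies the proposition. If $A$ is not large, then $\xi$ belongs to a computable finite set, and $X\in\Gamma\xi$. If $A$ is large, apply Lemma~\ref{lem:box} to $C\B$, with $A^2$ in place of $A$ and with exponent $\epsilon/4$. Claim~\ref{cl:key} excludes the first alternative. So $\Phi\xi$ lies in one member of a computable finite family of proper rational subspaces. By the choice of $\Phi$, this member contains $\Gamma\xi$, and hence $X$.

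\phead{Stage 3: proof of Claim~\ref{cl:key}.}
Suppose that $b_1,\dots,b_N\in A^\epsilon\B$ are linearly independent integer points. The \emph{scaled basis} is the basis above with each vector multiplied by its radius. In the scaled basis, $\B$ is the unit cube.

\phead{Step 1: $F$ is bounded on $\B$.}
Consider a coefficient of $F$ in the scaled basis. If none of its three arguments is one of the $A_id_i$, it is at most a constant times a product of three radii, each at most one. If one argument is $A_id_i$, the coefficient vanishes unless the other two lie in $U_h$ and $U_{h'}$ with $h,h'\le i$. In that case it is
\begin{equation}\label{eq:coef}
O\big(A_i(A_hA_{h'})^{-1/2}\big)=O(1).
\end{equation}

\phead{Step 2: there are no short integer vectors.}
Let $v\in\lambda\B$ be a nonzero integer vector. By nondegeneracy, some $F[v,b_k,b_l]$ is a nonzero integer. By Step~1,
\begin{equation}\label{eq:min}
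\lambda\ge cA^{-2\epsilon}.
\end{equation}
Minkowski's theorem gives $\vol\B\le CA^{2N\epsilon}$. Let $H$ be the matrix of $b_1,\dots,b_N$ in the scaled basis. Then $\norm H\le CA^\epsilon$ and $|\det H|\ge c/\vol\B$. Therefore
\begin{equation}\label{eq:cond}
\norm H\,\norm{H^{-1}}\le CA^{3N\epsilon}.
\end{equation}

\phead{Step 3: an approximate derivation.}
Choose $j\le s$ with $\rho:=A_j/A_{j+1}\ge A^{1/N}$. Note that $A_j\ge\rho$. Let
\[
W:=\spn(d_1,\dots,d_j),\qquad U:=U_1\oplus\dots\oplus U_j,
\]
and let $Y$ be the span of the remaining basis vectors, so that $Z_j=W\oplus Y$. Let $\delta$ equal $2$ on $W$, $-1$ on $U$, and $0$ on $Y$.

We show that all coefficients of $\delta F$ in the scaled basis are $O(\rho^{-1/2})$. The coefficients of $F$ of types $(W,U,U)$ and $(Y,Y,Y)$ contribute nothing to $\delta F$. All other coefficients of $F$ with an argument in $W$ are zero, since $F[W,Z_j,\cdot]=0$. The remaining ones have an argument in some $U_h$ with $h\le j$, and none in $W$. If no argument is one of the $A_id_i$, such a coefficient is $O(A_j^{-1/2})$. If one argument is $A_id_i$, then $i>j$, and \eqref{eq:coef} is $O((A_i/A_j)^{1/2})$ because $A_h\ge A_j$ and $A_{h'}\ge A_i$. Both bounds are $O(\rho^{-1/2})$.

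\phead{Step 4: an exact derivation.}
In the basis $b_1,\dots,b_N$, the form $F$ has integer coefficients of size $O(A^{3\epsilon})$. So the linear map $\delta'\mapsto\delta'F$ has an integer matrix with $N^2$ columns and entries $O(A^{3\epsilon})$. The product of its nonzero singular values is at least one, by the Cauchy--Binet formula. Hence the least of them is at least $cA^{-3\epsilon(N^2-1)}$.

In this basis, $\delta F$ has coefficients $O(A^{3\epsilon}\rho^{-1/2})$. So there is a real derivation $\delta'$ within $O(A^{3N^2\epsilon}\rho^{-1/2})$ of $\delta$. Returning to the scaled basis by \eqref{eq:cond}, we get
\[
\norm{\delta'-\delta}\le CA^{6N^2\epsilon}\rho^{-1/2}\le CA^{-1/(4N)}.
\]

\phead{Step 5: a positive summand.}
For large $A$, the eigenvalues of $\delta'$ lie within $1/4$ of $2$, $-1$, and $0$. Let $W',U',Y'$ be the corresponding real spectral subspaces. In the scaled basis, their spectral projections are within $O(A^{-1/(4N)})$ of the coordinate projections on $W,U,Y$. Only the types $(W',U',U')$ and $(Y',Y',Y')$ allow three eigenvalues with sum zero. So $B^*:=W'\oplus U'$ is a summand with complement $Y'$, the space $W'$ is flat, and $F[U',U',U']=0$.

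Let $w_0:=\sum_{i\le j}A_id_i$. By \eqref{eq:abel}, the form $F[w_0,\cdot,\cdot]$ on $U$ is at least $c$ times the squared scaled norm. By Step~1, for large $A$ the projection of $w_0$ on $W'$ gives a positive definite form on $U'$. So $B^*$ is positive, and $W_{B^*}=W'$.

Each $d_i$ lies in a block, so it lies in $B^*$ or in $Y'$. For $i\le j$, the projection of the scaled unit vector $A_id_i$ on $Y'$ is small, so $d_i\in B^*$. Being flat, $d_i$ then lies in $W'$. Comparing dimensions gives $W'=W$. No $d_i$ with $i>j$ lies in $B^*$, since it would then lie in $W$.

By Claim~\ref{cl:positive}, there is therefore a positive block $B$ such that the $d_i$ lying in $B$ span $W_B$ and all have $A_i\ge A_j\ge A^{1/N}$.

\phead{Step 6: the contradiction.}
If $B$ is a Pell block, then it is filled, and this contradicts \eqref{eq:short}. Otherwise, by Claim~\ref{cl:three}, $W_B$ lies in a rational flat subspace $E$, taken from a computable finite list. Every $Q_i$ vanishes on $E$, so $E\subseteq Z_s$. All radii of $\B$ along $Z_s$ are at least one. Hence $E\cap\B$ contains a ball of $E$ of radius $c$. It also contains $\pm A_id_i$ for some $d_i\in B$. So its volume in $E$ is at least $cA^{1/N}$. By Minkowski's theorem, $CA^{-1/N^2}\B$ contains a nonzero point of $E\cap\Z^N$. Since $2\epsilon<1/N^2$, this contradicts \eqref{eq:min} for large $A$.

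This proves Claim~\ref{cl:key} and Proposition~\ref{prop:orbit}, and completes the proof of Theorem~\ref{th:main}.\qed

\end{document}
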